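# Sampling the $\varphi^4_3$ Measure at the Cost of a Free Field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Monte Carlo methods that withstand mesh refinement usually rely on the target having a density with respect to a Gaussian law. The $\varphi^4_3$ measure is singular with respect to the Gaussian free field, so this route is closed. We show that it can nevertheless be sampled at the cost of a bounded number of free fields. For every fixed coupling and mass, we give an algorithm that starts from Gaussian noise and returns a configuration on the lattice with $N^3$ sites whose law is within $CN^{-1/100}$ of the target in total variation. It uses 25 fast Fourier transforms on the lattice and $O(N^3)$ further operations, with no warm start and no training. All but a vanishing fraction of the Fourier modes are produced by one Hamiltonian trajectory with five force evaluations. The remaining modes are produced by Langevin dynamics with an explicit effective drift.

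## 1. Introduction

Monte Carlo simulation is the main quantitative tool for non-Gaussian random fields. The field is replaced by its values on a mesh, and refining the mesh raises the cost in two ways: each sweep involves more variables, and more sweeps are needed. The first effect is unavoidable. This paper removes the second for the $\varphi^4_3$ model, the standard example of a field that is singular with respect to its Gaussian part. The cost we bound is that of producing a sample from scratch, burn-in included.

Mesh-independent algorithms are well understood for continuum targets of the form
$$
\Pi(dx)\propto e^{-\Phi(x)}\,\gamma(dx),\tag{1}
$$
with $\gamma$ Gaussian. Hybrid Monte Carlo (HMC) [13] can then be defined directly in infinite dimensions [5, 6], and the Crank–Nicolson sampler has a dimension-free spectral gap under conditions on $\Phi$ [18]. For $\varphi^4_3$ and the free field, (1) is false [2, 17]. Singularity also makes burn-in a problem in its own right. A spectral gap controls burn-in only in terms of the initial $\chi^2$-distance, and for a free-field start this distance diverges as the mesh is refined.

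Many schemes have been proposed to stop the number of sweeps from growing in lattice field theory. They include Fourier acceleration [3], multigrid updates [15], trivialising maps and normalising flows [22, 1, 11], and coarse-to-fine generation [12, 23, 19]. The last group is closest to our algorithm. For interacting fields, the evidence in these works is numerical or heuristic. The closest rigorous result we know of is due to Bauerschmidt and Dagallier [4], who prove a log-Sobolev inequality for $\varphi^4_3$ that is uniform in the mesh. It controls the Langevin dynamics in continuous time. On a mesh of width $1/N$, an explicit discretisation of those dynamics needs time steps of order at most $N^{-2}$, and hence at least order $N^5$ operations per unit of time.

Our main result, Theorem 5.1, is a sampler with
$$
\text{cost } O(N^3\log N),\qquad \text{total variation error } O(N^{-1/100}),
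$$
for all values of the coupling and the mass. The error refers to the joint law of all $N^3$ variables. The cost is optimal up to the logarithm, which comes only from a fixed number of fast Fourier transforms (FFTs).

The main step is a result on the high frequencies, Theorem 3.1. Given the frequencies below $N^\eta$, for any fixed $\eta>0$, the others are sampled accurately by an explicit volume-preserving map applied to Gaussian noise. The map consists of rotations and five kicks. Used as an HMC proposal for these frequencies, it has acceptance probability tending to one. A second step shows that the force on the low frequencies is given, with vanishing error, by a formula that can be evaluated without returning to the fine lattice.

Several ingredients are borrowed. The splitting into rotations and kicks is from [6], and we follow [5] in expressing the density of the transported law through the energy error. Choosing the kicks from a quadrature rule, to cancel errors of first order in a perturbation, goes back to [24, 20]. Quarter-period trajectories for nearly Gaussian targets appear in [7]. A polynomial shift of the free field is used in [2] to describe $\varphi^4_3$. Our estimates use the decomposition of Da Prato and Debussche [10] and one of the resonant products of the paracontrolled theory [8]; we prove the versions that we need.

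### 1.1. The Lattice $\varphi^4_3$ Model

Let $N$ be a power of two and $\Lambda=(N^{-1}\mathbb Z/\mathbb Z)^3$. For fields $g,g':\Lambda\to\mathbb R$ write
$$
\int g=N^{-3}\sum_{u\in\Lambda}g(u),\qquad \langle g,g'\rangle=\int gg',\qquad \|g\|=\langle g,g\rangle^{1/2}.
$$
Gradients $\nabla$, convolutions and kernels of operators refer to this normalisation. Let $\Delta g(u)=N^2\sum_{u'\sim u}(g(u')-g(u))$, and let $G$ be the convolution kernel of $(1-\Delta)^{-1}$. Fix $\lambda>0$ and $\mu\in\mathbb R$. For $s\ge0$ define
$$
\Pi^s(d\phi)\propto\exp\Big\{-\tfrac12\langle\phi,-\Delta\phi\rangle-\int\Big(\tfrac\lambda4\phi^4+\tfrac{\mu+a_N+s}{2}\phi^2\Big)\Big\}\,d\phi,\tag{2}
$$
where
$$
a_N=-3\lambda G(0)+6\lambda^2\int G^3
$$
is the usual counterterm, normalised as in [4]. The target is $\Pi^0$, and the extra mass $s$ will serve for annealing. Since $a_N$ is negative and of order $N$, the target is far from log-concave.

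Section 2 fixes notation and recalls the results we import. Section 3 constructs and analyses the Hamiltonian trajectory. Section 4 treats the low frequencies, and Section 5 assembles the sampler. Section 6 discusses the scope of the result. The longer estimates are in the Appendix.

## 2. Gaussian Measures on the Lattice

We expand $g(u)=\sum_k\hat g(k)e^{2\pi ik\cdot u}$ over $k\in(\mathbb Z/N\mathbb Z)^3$ and set $|k|=\max_i\operatorname{dist}(k_i,N\mathbb Z)$. This modulus obeys the triangle inequality. The eigenvalue of $-\Delta$ at $k$ lies between $16|k|^2$ and $12\pi^2|k|^2$. Let $P_R$ be the orthogonal projection onto the frequencies $|k|\le R$.

Throughout, $\eta>0$ is fixed and $N$ is large. Constants $C$ may depend on $\lambda,\mu,\eta$, and $\ell$ denotes any quantity bounded by $C(\log N)^C$. For a random variable $\xi\ge0$ and a number $A>0$ we write
$$
\xi\prec A\quad\text{if}\quad (\mathrm E\,\xi^p)^{1/p}\le C_{p,\epsilon}N^\epsilon A\quad\text{for all }p\ge1,\ \epsilon>0,
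$$
uniformly in $N$ and in all auxiliary parameters. Such bounds can be multiplied. They are preserved by conditional expectations, by averages against a probability measure, by sums of $\ell$ terms and by maxima of $N^C$ terms.

We need two known facts about (2).

**Proposition 2.1.** *If $\int g=0$, then $\mathrm E_{\Pi^s}e^{\langle g,\phi\rangle}\le\exp\{\frac12\langle g,(-\Delta)^{-1}g\rangle\}$.*

*Proof.* This is Gaussian domination [14], valid for nearest-neighbour ferromagnets on a torus of even side with any confining single-site potential. ∎

**Proposition 2.2.** *For all $N$, all $s\ge0$ and all smooth $F$, we have $\operatorname{Var}_{\Pi^s}F\le C\,\mathrm E_{\Pi^s}\|\nabla F\|^2$.*

*Proof.* Let $\chi(s)=\mathrm E_{\Pi^s}(\int\phi)^2$. By [4, Section 2], the inverse log-Sobolev constant of $\Pi^s$, and hence its Poincaré constant, is at most
$$
\int_0^\infty\exp\Big\{-2\int_0^t\Big(\frac1\tau-\frac{\chi(s+1/\tau)}{\tau^2}\Big)d\tau\Big\}\,dt .
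$$
At $s=0$ this integral is bounded in $N$, for every $\lambda$ and $\mu$. That is how Theorem 1.1(i) of [4] is proved, and its hypothesis $\sup_N\chi(0)<\infty$ holds in any fixed volume, as recalled there. By the second Griffiths inequality $\chi$ is non-increasing, so the integral is largest at $s=0$. ∎

Let $\sigma_1(k)=(1+|k|)^{-2}$ and $\sigma_{n+1}(k)=\sum_l\sigma_1(l)\sigma_n(k-l)$. For $R\ge1$ and any $k_0$,
$$
\sum_{|k-k_0|\le R}\sigma_1(k)\le CR,\qquad \sigma_2(k)\le\frac{C}{1+|k|},\qquad \sigma_3(k)\le C\log N.\tag{3}
$$
For the first bound, treat $|k|\le R$ and $|k|>R$ separately. For the second, restrict by symmetry to $|l|\le|k-l|$, where $|k-l|\ge\max(|l|,|k|/2)$. The third follows from the second by Hölder's inequality.

By Proposition 2.1 and (3), $P_R\phi(u)-\int\phi$ is sub-Gaussian with variance parameter $CR$. The variable $\int\phi$ is centred and 1-Lipschitz, so Proposition 2.2 bounds all its moments. Therefore
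$$
\|P_R\phi\|_\infty\prec R^{1/2}\qquad(\phi\sim\Pi^s,\ s\ge 0,\ R\ge1).\tag{4}
$$

Let $M$ be a power of two with $N^\eta\le M\le N/16$. We write $\phi=\psi+x$, with $x$ in a subspace $\mathcal H$, in one of two ways.

- **Split setting.** Here $0\le s\le M$, $\psi=P_M\phi$ and $\mathcal H=\operatorname{Ran}(I-P_M)$. We put $\mathcal C=(I-P_M)(1-\Delta)^{-1}$ and $b=\mu+a_N+s-1$.
- **Massive setting.** Here $s=M^2$, $\psi=0$ and $\mathcal H=\mathbb R^\Lambda$. We put $\mathcal C=(1+M^2-\Delta)^{-1}$ and $b=\mu+a_N-1$.

In both settings the conditional law of $x$ given $\psi$ is
$$
\Pi_\psi(dx)\propto e^{-\Phi(\psi+x)}\gamma(dx),\qquad\gamma=N(0,\mathcal C),\qquad\Phi(\phi)=\int\big(\tfrac\lambda4\phi^4+\tfrac b2\phi^2\big).\tag{5}
$$
Let $\Gamma$ be the kernel of $\mathcal C$, so that $0\le\hat\Gamma\le\sigma_1$. The force is the pointwise polynomial
$$
\nabla\Phi(\phi)=f(\phi)=\lambda\big(\phi^3-3\Gamma(0)\phi\big)+r\phi,\qquad r=b+3\lambda\Gamma(0).
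$$
We have $0\le G(0)-\Gamma(0)\le C\sum_k\min(\sigma_1,M^2\sigma_1^2)\le CM$ and $0\le\int G^3\le\sigma_3(0)$. Hence
$$
|r|\le CM.\tag{6}
$$

We equip $\mathcal H$ and its Cartesian powers with the Cameron–Martin norm, given on $\mathcal H$ by $|h|_{\mathcal C}^2=\langle h,\mathcal C^{-1}h\rangle$. The corresponding gradient is $D=\mathcal C\nabla$. If $F$ is smooth and $\nu=e^F\gamma^{\otimes n}$ is a probability measure, the Gaussian log-Sobolev inequality [16] states that
$$
\mathrm{KL}(\nu\,\|\,\gamma^{\otimes n})\le\tfrac12\,\mathrm E_\nu|DF|_{\mathcal C}^2.\tag{7}
$$

## 3. A Hamiltonian Trajectory for the High Frequencies

This section applies to both settings. The field $\psi$ always has the law induced by $\Pi^s$.

### 3.1. Hamiltonian Dynamics

For $z=(x,v)\in\mathcal H^2$ let
$$
H_0(z)=\tfrac12|x|_{\mathcal C}^2+\tfrac12|v|_{\mathcal C}^2,\qquad H(z)=H_0(z)+\Phi(\psi+x).
$$
The equations $\dot x=v$, $\dot v=-x-\mathcal Cf(\psi+x)$ conserve $H$. They split into rotations and kicks:
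$$
\mathcal R_\theta(x,v)=(x\cos\theta+v\sin\theta,\ -x\sin\theta+v\cos\theta),\qquad
\mathcal K_w(x,v)=(x,\ v-w\,\mathcal Cf(\psi+x)).
$$
Both maps preserve volume, and $\mathcal K_w^{-1}=\mathcal K_{-w}$.

Suppose we start from $\gamma\otimes\gamma$. The velocity is then in equilibrium and the position is not. A rotation by $\pi/2$ exchanges the two up to sign, so one may hope that a trajectory of this length moves the discrepancy into the velocity, which can be discarded.

### 3.2. A Five-Kick Integrator

Choose nodes $0<\theta_1<\dots<\theta_5<\pi/2$ and weights $w_1,\dots,w_5$, symmetric about $\pi/4$, such that
$$
\sum_{i=1}^5w_i\,q(\theta_i)=\int_0^{\pi/2}q(\theta)\,d\theta\tag{8}
$$
for every trigonometric polynomial $q$ of degree at most four.

To construct them, put $t=\theta-\pi/4$. A symmetric rule is exact on the odd part of $q$, and the even part is a polynomial of degree at most four in $\cos t$. Consider the image of Lebesgue measure on $[-\pi/4,\pi/4]$ under the cosine. Its three-point Gauss–Radau rule with fixed node $1$ is exact to degree four. Divide each of the other two weights equally between the corresponding points $\pm t$.

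Define
$$
\Psi=\mathcal R_{\pi/2-\theta_5}\circ\mathcal K_{w_5}\circ\mathcal R_{\theta_5-\theta_4}\circ\cdots\circ\mathcal R_{\theta_2-\theta_1}\circ\mathcal K_{w_1}\circ\mathcal R_{\theta_1},
$$
and write $\Psi^x,\Psi^v$ for its components. The resulting procedure is in Table 1.

> *Trajectory, given $\psi$:*
>
> (i) Draw $\xi,\xi'\sim\gamma$ independently.
>
> (ii) Return $\Psi^x(\xi,\xi')$.

**Table 1.** Approximate sampling from $\Pi_\psi$.

Let $\delta H(z)=H(\Psi z)-H(z)$, and let $z_i=(x_i,v_i)$ be the state just before the $i$th kick. Introduce
$$
U_+(x,v)=\Phi(\psi+x),\qquad U_-(x,v)=\Phi(\psi-v),\qquad U_0(x,v)=\langle f(\psi+x),v\rangle .
$$
The function $\theta\mapsto U_0(\mathcal R_\theta z)$ is the derivative of $U_+(\mathcal R_\theta z)$, and it is a trigonometric polynomial of degree at most four. So (8) gives
$$
U_+(\mathcal R_{\pi/2}z)-U_+(z)=\sum_iw_iU_0(\mathcal R_{\theta_i}z).
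$$
Rotations preserve $H_0$, and the $i$th kick changes it by $-w_iU_0(z_i)+\frac12w_i^2|\mathcal Cf(\psi+x_i)|_{\mathcal C}^2$. Therefore
$$
\begin{aligned}
\delta H(z)={}&\big\{U_+(\Psi z)-U_+(\mathcal R_{\pi/2}z)\big\}-\sum_iw_i\big\{U_0(z_i)-U_0(\mathcal R_{\theta_i}z)\big\}\\
&+\tfrac12\sum_iw_i^2\,|\mathcal Cf(\psi+x_i)|_{\mathcal C}^2 .
\end{aligned}\tag{9}
$$
Every term is of at least second order in $\Phi$. We also set
$$
\mathcal E(z)=\delta H(z)-\big\{U_-(\Psi z)-U_-(\mathcal R_{\pi/2}z)\big\}.\tag{10}
$$

Let $Q$ be the image of $\gamma^{\otimes2}$ under $\Psi$, with marginals $Q^x$ and $Q^v$. By volume preservation, its density with respect to $\gamma^{\otimes2}$ at $\Psi z$ is $\exp\{H_0(\Psi z)-H_0(z)\}$. Since $U_-(\mathcal R_{\pi/2}z)=U_+(z)$, this reads
$$
\frac{dQ}{d\gamma^{\otimes2}}(x,v)=\exp\big\{-\Phi(\psi+x)+\Phi(\psi-v)+\mathcal E(\Psi^{-1}(x,v))\big\}.\tag{11}
$$
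If $\mathcal E$ were constant, $Q^x$ would equal $\Pi_\psi$. We will show that $D\mathcal E$ is small on the relevant configurations.

### 3.3. Regular Fields

All scales below are powers of two. For a base scale $K\in[M,N]$ let $B_K=P_K$, and let $B_R=P_R-P_{R/2}$ for $K<R\le N$. For $|\alpha|\le2$ put
$$
[g]_{\alpha,K}=\max_{K\le R\le N}R^\alpha\|B_Rg\|_\infty .
$$
We drop $K$ from the notation when it is clear. Set $\mathcal C_M=\mathcal C$, and $\mathcal C_K=(I-P_K)\mathcal C$ for $K>M$. Base scales other than $M$ are needed only for the proof of Proposition 3.5.

**Proposition 3.1.**

(i) *If $\alpha\le\beta$, then $[g]_\alpha\le K^{\alpha-\beta}[g]_\beta$. If also $\alpha+\beta\ge0$, then $[gg']_\alpha\le\ell K^{-\beta}[g]_\alpha[g']_\beta$.*

(ii) *For $\alpha\le0$, we have $[\mathcal C_Kg]_{\alpha+2}\le\ell\,[g]_\alpha$.*

(iii) *If $K\le K'$, then $[g]_{1/2,K}\le\ell\,[g]_{1/2,K'}$ and $[g]_{-1,K}\le\ell\,(K'/K)[g]_{-1,K'}$.*

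(iv) *For $h\in\mathcal H$, we have $|\mathcal Cg|_{\mathcal C}\le\ell\,[g]_{-1,M}$ and $|\mathcal C(gh)|_{\mathcal C}\le\ell M^{-1}[g]_{-1,M}|h|_{\mathcal C}$.*

*Proof.* Given in Appendix A.1. ∎

Call a family $\mathcal X$ of jointly Gaussian fields *admissible* if each member has law $\gamma$ and
$$
\mathrm E\,X(u)X'(u')=\rho(X,X')\,\Gamma(u-u')\qquad(X,X'\in\mathcal X)
$$
for some numbers $\rho(X,X')\in[-1,1]$. We always include in $\mathcal X$ the finite linear combinations of its members that have law $\gamma$. Colons denote pointwise Wick products. Thus ${:}X^2{:}=X^2-\Gamma(0)$ and ${:}X^3{:}=X^3-3\Gamma(0)X$. For independent $X,X'$ we have ${:}XX'{:}=XX'$ and ${:}X^2X'{:}={:}X^2{:}\,X'$.

**Proposition 3.2.** *For members $X_1,\dots,X_5$ of an admissible family and any base scale $K$,*
$$
[\,{:}X_1\cdots X_n{:}\,]_{-n/2}\prec1\quad(n=1,2,3),\qquad
\big[\,{:}X_1X_2{:}\;\mathcal C_K({:}X_3X_4X_5{:})\,\big]_{-1}\prec K^{-1/2}.
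$$

*Proof.* Given in Appendix A.2. ∎

Fix an admissible family $\mathcal X$. A random field $Y$, which may depend on $\mathcal X$ in any way, has *size $A$* at base scale $K$ if
$$
[Y]_{1/2}\prec A\qquad\text{and}\qquad[\,{:}XX'{:}\,Y\,]_{-1}\prec AK^{-1/2},
$$
with constants uniform over $X,X'\in\mathcal X$. Size is an upper bound. It scales linearly, and it is preserved by bounded linear combinations and by averages.

**Proposition 3.3.** *Let $X,X',X''\in\mathcal X$ and $\kappa\ge1$. At any base scale $K$:*

(i) *If $[g]_{-1}\prec AK^{1/2}$, then $\mathcal C_Kg$ has size $A$. If $Y=P_KY$ and $\|Y\|_\infty\prec AK^{-1/2}$, then $Y$ has size $A$.*

(ii) *The field $\mathcal C_K({:}XX'X''{:})$ has size $1$.*

(iii) *If $Y$ has size $A$ and $Z,Z'$ have size $\kappa K$, then each of ${:}XX'{:}\,Y$, $XZY$, $ZZ'Y$ and $rY$ satisfies $[\,\cdot\,]_{-1}\prec\kappa^2AK^{-1/2}$.*

(iv) *If $Z$ has size $\kappa K$, then $\mathcal C_Kf(X+Z)$ has size $\kappa^3$.*

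*Proof.* In (i), both fields satisfy $[\,\cdot\,]_1\prec AK^{1/2}$. The two conditions for size $A$ follow from Proposition 3.1(i) with $\beta=1$ and from Proposition 3.2. Part (ii) follows from Propositions 3.1(ii) and 3.2.

In (iii), the first product is covered by the definition. Proposition 3.1(i) gives in turn
$$
[ZY]_{1/2}\prec\kappa AK^{1/2},\qquad[XZY]_{-1/2}\prec\kappa A,\qquad[ZZ'Y]_{1/2}\prec\kappa^2AK,
$$
and (6) gives $[rY]_{1/2}\prec AK$. Lowering the index to $-1$ proves (iii).

For (iv), expand
$$
f(X+Z)=\lambda\,{:}X^3{:}+\lambda\big(3\,{:}X^2{:}\,Z+3XZ^2+Z^3\big)+rZ+rX.
$$
By (iii) and $[rX]_{-1}\prec K^{1/2}$, every term after the first satisfies $[\,\cdot\,]_{-1}\prec\kappa^3K^{1/2}$. Now apply (i) and (ii). ∎

From here on the base scale is $M$ unless stated otherwise. A random field is *regular* if it equals $X+Z$ with $X\in\mathcal X$ and $Z$ of size $M$. Two regular fields form a *regular pair* if their Gaussian parts are independent. By (4) and Proposition 3.3(i), $\psi$ has size $M$, so adding $\psi$ preserves regularity.

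**Proposition 3.4.** *Let $\phi$ be regular and let $Y$ have size $A$. Then $\mathcal Cf(\phi)$ has size $1$, and*
$$
[f'(\phi)Y]_{-1}\prec AM^{-1/2},\qquad[f'(\phi)]_{-1}\prec1.
$$
*If $(\phi,v)$ is a regular pair, then $\mathcal C(f'(\phi)v)$ has size $1$ and $[f''(\phi)vY]_{-1}\prec AM^{-1/2}$.*

*Proof.* The first claim is Proposition 3.3(iv). Write $\phi=X+Z$ and $v=X'+Z'$. Then
$$
\begin{aligned}
f'(\phi)&=3\lambda\big({:}X^2{:}+2XZ+Z^2\big)+r,\\
f''(\phi)v&=6\lambda\big({:}XX'{:}+XZ'+X'Z+ZZ'\big),\\
f'(\phi)v&=3\lambda\,{:}X^2X'{:}+3\lambda\big(2\,{:}XX'{:}\,Z+X'Z^2\big)+rX'+f'(\phi)Z'.
\end{aligned}
$$
The two bounds involving $Y$ follow from Proposition 3.3(iii). Taking the constant field $Y=1$, which has size $M^{1/2}$, gives $[f'(\phi)]_{-1}\prec1$. In the last line, every term after the first satisfies $[\,\cdot\,]_{-1}\prec M^{1/2}$, so Proposition 3.3(i)–(ii) applies. ∎

The next result shows that a sample from the interacting measure is regular. No smallness of $\lambda$ is needed, because (4) controls the large scales.

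**Proposition 3.5.** *One can construct $\psi$ together with $\mathcal H$-valued processes $(X_t)_{t\in\mathbb R}$ and $(Y_t)_{t\in\mathbb R}$ such that:*

(i) *$(X_t)$ is centred Gaussian and independent of $\psi$, with $\mathrm E\,X_t(u)X_\tau(u')=e^{-|t-\tau|}\Gamma(u-u')$.*

(ii) *For each $t$, the field $\phi_t=\psi+X_t+Y_t$ has law $\Pi^s$, and*
$$
Y_t=-\int_{-\infty}^te^{\tau-t}\,\mathcal Cf(\phi_\tau)\,d\tau.\tag{12}
$$

(iii) *$Y_t$ has size $1$ relative to any admissible family containing all the $X_\tau$.*

*Proof.* Given in Appendix A.3. ∎

### 3.4. Proof of Accuracy for the Trajectory

Operator norms and adjoints in this subsection refer to $|\cdot|_{\mathcal C}$.

**Proposition 3.6.** *Let $z$ be a regular pair with values in $\mathcal H^2$. Then $\Psi z$ and $\Psi^{-1}z$ are regular pairs. The Jacobian of $\Psi$ at $z$ and its inverse have operator norms $\prec1$. Moreover,*
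$$
|D\,\delta H(z)|_{\mathcal C}+|D\mathcal E(z)|_{\mathcal C}\prec M^{-1/2}.
$$

*Proof.* Rotations preserve regular pairs. By Proposition 3.4, a kick adds a field of size $1$. Hence all intermediate states of $\Psi$ and of $\Psi^{-1}$ are regular pairs.

The Jacobian of the $i$th kick is $I+\mathcal A_i$, with inverse $I-\mathcal A_i$, where
$$
\mathcal A_i(h,h')=\big(0,\ -w_i\,\mathcal C(f'(\psi+x_i)h)\big),\qquad
\mathcal A_i^*(h,h')=\big(-w_i\,\mathcal C(f'(\psi+x_i)h'),\ 0\big).
$$
Propositions 3.1(iv) and 3.4 give
$$
\|\mathcal A_i\|_{\rm op}\prec M^{-1},\qquad|\mathcal A_i^*y|_{\mathcal C}\prec M^{-1/2}\quad\text{if both components of $y$ have size }1.\tag{13}
$$
The first bound proves the claim about Jacobians, and the same claim for every initial segment of $\Psi$.

Each bracket in (9) and (10) has the form $U(\tilde z)-U(\mathcal R_\theta z)$. Here $U\in\{U_+,U_-,U_0\}$, and $\tilde z$ is the image of $z$ under an initial segment of $\Psi$ with total angle $\theta$. If $J$ is the Jacobian of that segment, the gradient of the bracket is
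$$
\mathcal R_\theta^*\big\{DU(\tilde z)-DU(\mathcal R_\theta z)\big\}+(J-\mathcal R_\theta)^*DU(\tilde z).\tag{14}
$$
The three gradients involved are
$$
DU_+=\big(\mathcal Cf(\psi+x),\,0\big),\qquad DU_-=\big(0,\,-\mathcal Cf(\psi-v)\big),\qquad DU_0=\big(\mathcal C(f'(\psi+x)v),\ \mathcal Cf(\psi+x)\big).
$$
At a regular pair, all their components have size $1$.

The difference $\tilde z-\mathcal R_\theta z$ is a sum of rotated kicks, so its components have size $1$. The line segment joining the two points therefore consists of regular pairs. Differentiating $DU$ along this segment produces terms
$$
\mathcal C(f'(\psi+x)Y),\qquad\mathcal C(f'(\psi-v)Y),\qquad\mathcal C(f''(\psi+x)vY),
$$
with $Y$ of size $1$. By Propositions 3.4 and 3.1(iv), each has $|\cdot|_{\mathcal C}\prec M^{-1/2}$. This bounds the first term of (14).

Next, $(J-\mathcal R_\theta)^*$ is a sum of at most 31 products of rotations and operators $\mathcal A_i^*$, and each product contains at least one $\mathcal A_i^*$. The first of these to act is applied to a rotation of $DU(\tilde z)$, whose components have size $1$. Using the second bound of (13) for this factor and the first bound for the others, we find that the second term of (14) also has norm $\prec M^{-1/2}$.

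Finally, with $\phi=\psi+x$, the gradient of $\frac12|\mathcal Cf(\phi)|_{\mathcal C}^2$ in $x$ is $\mathcal C(f'(\phi)\,\mathcal Cf(\phi))$. Its norm is $\prec M^{-1/2}$, because $\mathcal Cf(\phi)$ has size $1$. The chain rule then bounds the gradient of the last sum in (9). ∎

**Theorem 3.1.** *In either setting, for every $\epsilon>0$, the output law $Q^x$ of Table 1 satisfies*
$$
\mathrm E\,\mathrm{KL}(\Pi_\psi\,\|\,Q^x)\le C_\epsilon N^\epsilon M^{-1},\tag{15}
$$
*where the expectation is over $\psi$. Moreover, if $z\sim\Pi_\psi\otimes\gamma$ given $\psi$, then*
$$
\mathrm E\big[1\wedge e^{-\delta H(z)}\big]\ge1-C_\epsilon N^\epsilon M^{-1/2}.\tag{16}
$$

*Proof.* All laws and densities below are conditional on $\psi$, while the bounds $\prec$ include the average over $\psi$.

Put $\tilde{\mathcal E}=\mathcal E\circ\Psi^{-1}$. By (11), $Q^v$ has density $\exp\{\Phi(\psi-v)+L(v)\}$ with respect to $\gamma$, where
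$$
L(v)=\log\int e^{-\Phi(\psi+x)+\tilde{\mathcal E}(x,v)}\gamma(dx),\qquad DL(v)=\mathrm E_Q\big[D_v\tilde{\mathcal E}\mid v\big].
$$
Differentiation under the integral is legitimate. Indeed $\Psi$ and $\Psi^{-1}$ are polynomial maps, so the Lebesgue density of $Q$ is a positive Schwartz function.

Take the processes of Proposition 3.5, and fields $\xi,\xi',\xi''\sim\gamma$ that are independent of each other, of $\psi$ and of these processes. Use the admissible family generated by $(X_t)$ and $\xi,\xi',\xi''$. Put $V=\Psi^v(\xi,\xi')$. This field has law $Q^v$ and is regular, with Gaussian part $-\xi$. Proposition 3.6, applied to $(\xi,\xi')$, and conditional Jensen give
$$
|DL(V)|_{\mathcal C}\prec M^{-1/2}.\tag{17}
$$

The pair $(X_0+Y_0,V)$ is regular and has law $\Pi_\psi\otimes Q^v$. By (5) and (11), the density of this law with respect to $Q$ is proportional to $\exp\{L(v)-\tilde{\mathcal E}(x,v)\}$. Hence $\zeta=\Psi^{-1}(X_0+Y_0,V)$ has density $e^F$ with respect to $\gamma^{\otimes2}$, where
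$$
F=L\circ\Psi^v-\mathcal E+\text{const}.
$$
The pair $\zeta$ is regular and $\Psi^v\zeta=V$. So (17) and Proposition 3.6 give $|DF(\zeta)|_{\mathcal C}\prec M^{-1/2}$. By (7), and because relative entropy is invariant under the bijection $\Psi$,
$$
\mathrm E\,\mathrm{KL}(\Pi_\psi\otimes Q^v\,\|\,Q)\le C_\epsilon N^\epsilon M^{-1}.
$$
Passing to first marginals proves (15).

For (16), let $z=(X_0+Y_0,\xi'')$, and let $\nu$ be the law of $(x',v')=\Psi z$. By volume preservation, $\nu$ has density $\exp\{\delta H\circ\Psi^{-1}\}$ with respect to $\Pi_\psi\otimes\gamma$. Consequently
$$
\mathrm E\big[1\wedge e^{-\delta H(z)}\mid\psi\big]=1-\|\nu-\Pi_\psi\otimes\gamma\|_{\rm TV}.
$$
The pair $(x',V)$ is regular, with Gaussian parts $\xi''$ and $-\xi$. Put $\zeta'=\Psi^{-1}(x',V)$. The log-density of $(\zeta',v')$ with respect to $\gamma^{\otimes3}$ is
$$
F(\zeta')+\delta H\big(\Psi^{-1}(\Psi^x\zeta',v')\big).
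$$
By (17) and Proposition 3.6, applied at $\zeta'$ and at $z$, its gradient has norm $\prec M^{-1/2}$. Apply (7), map $\zeta'$ forward by $\Psi$ and discard $V$. This gives $\mathrm E\,\mathrm{KL}(\nu\,\|\,Q^x\otimes\gamma)\le C_\epsilon N^\epsilon M^{-1}$. Pinsker's inequality and (15) now yield (16). ∎

**Remark 3.1.** The rule (8) is symmetric, so $\Psi$ is time-reversible. A Metropolis test therefore turns it into an HMC move that leaves $\Pi_\psi$ exactly invariant, and (16) bounds the mean acceptance probability of that move. The sampler of Section 5 needs only (15).

## 4. Langevin Dynamics for the Low Frequencies

We now work in the split setting. Let $\pi^s$ be the law of $\psi=P_M\phi$ under $\Pi^s$. It has a smooth positive density on $\operatorname{Ran}P_M$, with
$$
\nabla\log\pi^s(\psi)=-(1-\Delta)\psi-P_M\,\mathrm E[f(\phi)\mid\psi].\tag{18}
$$
It inherits the Poincaré inequality of Proposition 2.2.

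### 4.1. Calculation of the Drift

Let $p(y)=\lambda y^3+ry$, and let $\Gamma^n$ denote the pointwise power of $\Gamma$. Define
$$
\beta_s(\psi)=-(1-\Delta)\psi-P_M\Big\{p(\psi)-\sum_{n=1}^3\frac1{n!}\,p^{(n)}(\psi)\,\big(\Gamma^n*p^{(n-1)}(\psi)\big)\Big\}.\tag{19}
$$
This is the force of Wilson's effective action, truncated at second order.

**Proposition 4.1.** *If $\psi\sim\pi^s$, then $\|\nabla\log\pi^s(\psi)-\beta_s(\psi)\|\prec M^{-1/2}$.*

*Proof.* Given in Appendix A.4. ∎

**Remark 4.1.** The drift is cheap to evaluate. It depends on the fine lattice only through $r$, the eigenvalues of $\Delta$ for $|k|\le M$, and the Fourier coefficients of $\Gamma,\Gamma^2,\Gamma^3$ for $|k|\le3M$. These coefficients do not depend on $s$, and three FFTs on $\Lambda$ compute them. Every product in (19) has frequencies of modulus at most $5M$, so there is no aliasing on any grid with at least $16M$ points per side. Each evaluation of $\beta_s$ can thus be done exactly in $O(M^3\log M)$ operations.

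### 4.2. The Euler Scheme

Put $h=M^{-8}$ and $t_*=\lceil\log^2N\rceil$. Let $\mathsf T_s$ be the Markov kernel given by $t_*/h$ steps of
$$
\psi\ \longmapsto\ \psi+h\,\beta_s(\psi)+\sqrt{2h}\,\omega,
$$
where the $\omega$ are independent standard Gaussian vectors in $(\operatorname{Ran}P_M,\|\cdot\|)$.

**Proposition 4.2.** *For every $\epsilon>0$, uniformly over measurable sets $A$ and $s\in[0,M]$,*
$$
\int\big|\mathsf T_s(\psi,A)-\pi^s(A)\big|\,\pi^s(d\psi)\le C_\epsilon N^\epsilon M^{-1/2}.
$$

*Proof.* Given in Appendix A.5. ∎

## 5. The Complete Sampler

Let $m$ be the largest power of two not exceeding $N^{1/45}$, and set
$$
M=m^{11},\qquad s_j=m^2-jm^{-3}\quad(0\le j\le m^5).
$$
We take $\eta=1/50$. For large $N$, the earlier results then apply with any of $m$, $m^2$ and $m^{11}$ in the role of $M$. The algorithm is in Table 2.

> *Sampler for $\Pi^0$:*
>
> (i) Run Table 1 in the massive setting at scale $m$. Let $\psi_0$ be the image of its output under $P_M$.
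>
> (ii) For $j=1,\dots,m^5$, draw $\psi_j\sim\mathsf T_{s_j}(\psi_{j-1},\cdot)$, in the split setting at scale $M$. Call the last state $\psi$.
>
> (iii) Run Table 1 in the split setting at scale $M$, with $s=0$ and this $\psi$. Call its output $x$.
>
> (iv) Return $\phi=\psi+x$.

**Table 2.** Sampling the lattice $\varphi^4_3$ measure.

**Theorem 5.1.** *Let $\lambda>0$ and $\mu\in\mathbb R$. There are constants $C$ and $N_0$ such that, for every power of two $N\ge N_0$, the output of Table 2 satisfies*
$$
\|\operatorname{Law}(\phi)-\Pi^0\|_{\rm TV}\le CN^{-1/100}.
$$
*The algorithm uses 25 FFTs on $\Lambda$, together with $O(N^3)$ further real arithmetic operations and standard Gaussian variables.*

*Proof.* We first show that consecutive annealing laws overlap. Let $S(\phi)=\int\phi^2+a_N/(3\lambda)$. For $0\le s\le m^2$, apply Propositions 3.5 and 3.4 in the split setting at scale $m^2$. Under $\Pi^s$ they give
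$$
\Big|\int f'(\phi)\Big|\le\|P_{m^2}f'(\phi)\|_\infty\le m^2\,[f'(\phi)]_{-1,m^2}\prec m^2 .
$$
Since $\int f'(\phi)=3\lambda S+\mu+s-1$, we obtain $|S|\prec m^2$. The event $\Omega=\{|S|\le m^3\}$ therefore has probability at least $1-C/N\ge1/2$ under every such $\Pi^s$. On $\Omega$,
$$
\frac{d\Pi^{s_{j-1}}}{d\Pi^{s_j}}=\frac{e^{-S/(2m^3)}}{\mathrm E_{\Pi^{s_j}}e^{-S/(2m^3)}}\le2e<6 .
$$
Projecting by $P_M$, we may write $\pi^{s_{j-1}}=q_j\pi^{s_j}+\varrho_j$, where $0\le q_j\le6$ and $\varrho_j$ is a positive measure of mass at most $C/N$. Proposition 4.2 now gives
$$
\|\pi^{s_{j-1}}\mathsf T_{s_j}-\pi^{s_j}\|_{\rm TV}\le C_\epsilon N^\epsilon M^{-1/2}.
$$

By (15) and Pinsker's inequality, the law of $\psi_0$ is within $C_\epsilon N^\epsilon m^{-1/2}$ of $\pi^{s_0}$. For the same reason, steps (iii)–(iv) applied to an exact sample from $\pi^0$ would produce a law within $C_\epsilon N^\epsilon M^{-1/2}$ of $\Pi^0$. Markov kernels do not increase total variation, so the errors add:
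$$
\|\operatorname{Law}(\phi)-\Pi^0\|_{\rm TV}\le C_\epsilon N^\epsilon\big(m^{-1/2}+(m^5+1)M^{-1/2}\big)\le C_\epsilon' N^{\epsilon-1/90}.
$$
Taking $\epsilon=1/900$ proves the error bound.

For the cost, we store all fields in Fourier coordinates. Gaussian draws, rotations and applications of $\mathcal C$ then take $O(N^3)$ operations each. Each of the ten kicks needs two FFTs. Three more are needed for Remark 4.1, one for $a_N$ and one for the output, making 25. Step (ii) costs
$$
O\big(m^5\cdot t_*M^8\cdot M^3\log M\big)=O(m^{126}\log^3N)=O(N^{14/5}\log^3N),
$$
which is $o(N^3)$. ∎

## 6. Discussion and Further Directions

We have shown that singularity with respect to the free field does not force the number of sweeps to grow. For the lattice $\varphi^4_3$ model, ten force evaluations on the fine lattice suffice to produce an asymptotically exact sample from Gaussian noise. Several questions remain.

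- Theorem 5.1 is asymptotic. We have not optimised the exponent $1/100$, and the parameters of Table 2 are not meant for practical lattice sizes. Most of the loss comes from the annealing stage. The trajectory alone has total variation error at most $C_\epsilon N^\epsilon M^{-1/2}$ for any permitted $M$, so it is the natural part to test numerically.

- The output is approximate. We do not know whether exact samples can be drawn at the same expected cost.

- The volume and the parameters $\lambda,\mu$ are fixed as $N\to\infty$. The result concerns the continuum limit and makes no claim about the phase transition in infinite volume.

- For long-range models closer to the critical dimension, second-order terms in the energy error should cease to be negligible. It would be interesting to treat them with splittings that are exact to a higher order in $\Phi$.

## Appendix A. Proofs

### A.1. Proof of Proposition 3.1

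The kernel of $P_R$ is a product of three Dirichlet kernels. Hence $P_R$ and $B_R$ have norm at most $\ell$ on $L^\infty$.

We also use the following fact. If $k=l+l'$ and the three frequencies lie in blocks $R,S,T$, then
$$
\text{the largest of }R,S,T\text{ is at most twice the second largest.}\tag{20}
$$
Otherwise the largest scale would exceed $K$ and be at least four times each of the others. The corresponding frequency would then have modulus greater than the sum of the other two moduli.

(i) The first claim is immediate. For the second,
$$
R^\alpha\|B_R(B_Sg\,B_Tg')\|_\infty\le\ell\,R^\alpha S^{-\alpha}T^{-\beta}[g]_\alpha[g']_\beta ,
$$
and only triples satisfying (20) contribute. There are three cases for the factor $R^\alpha S^{-\alpha}T^{-\beta}$.

- If $T$ is the smallest scale, the factor is at most $CT^{-\beta}$.
- If $S$ is the smallest, it is at most $CT^{\alpha-\beta}S^{-\alpha}\le CS^{-\beta}$.
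- If $R$ is the smallest, it is at most $CR^\alpha T^{-\alpha-\beta}\le CR^{-\beta}$.

Since $\beta\ge0$, each is at most $CK^{-\beta}$. There are at most $\ell$ pairs $(S,T)$.

(ii) Suppose $g=B_Rg$ with $R>K$. The heat semigroup is a contraction on $L^\infty$. Also $\|g\|_\infty\le N^{3/2}\|g\|$, and $-\Delta\ge4R^2$ on this block. Therefore
$$
\|e^{t\Delta}g\|_\infty\le\min\big(1,N^{3/2}e^{-4tR^2}\big)\|g\|_\infty .
$$
On this block $\mathcal C_K=\int_0^\infty e^{-at}e^{t\Delta}dt$ for some $a\ge1$, so $\|\mathcal C_Kg\|_\infty\le\ell R^{-2}\|g\|_\infty$. On the lowest block $\mathcal C_K$ vanishes, except in the massive setting with $K=M$. In that case its norm on $L^\infty$ is at most $M^{-2}$.

(iii) The blocks above $K'$ are the same for both base scales. For $K\le R\le K'$, the blocks at base $K$ satisfy $\|B_Rg\|_\infty\le\ell\|P_{K'}g\|_\infty$. Both inequalities follow.

(iv) At base $M$, we have $\hat\Gamma\le R^{-2}$ on block $R$. Hence
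$$
|\mathcal Cg|_{\mathcal C}^2\le\sum_RR^{-2}\|B_Rg\|^2\le\ell\,[g]_{-1}^2 ,
$$
and $\|B_Sh\|\le S^{-1}|h|_{\mathcal C}$ for $h\in\mathcal H$. The Cameron–Martin inner product of $\mathcal C(gh)$ with $h'\in\mathcal H$ is $\int ghh'$. Summing over triples that satisfy (20),
$$
\Big|\int ghh'\Big|\le\sum_{R,S,T}\frac{R}{ST}\,[g]_{-1}|h|_{\mathcal C}|h'|_{\mathcal C}.
$$
For such triples $R\le2\max(S,T)$, so $R/(ST)\le2/M$. ∎

### A.2. Proof of Proposition 3.2

We have $\mathrm E\,\hat X_i(k)\hat X_j(l)=\rho(X_i,X_j)\hat\Gamma(k)\mathbf 1_{k+l=0}$. Wick's theorem and the Cauchy–Schwarz inequality give, for any deterministic coefficients $c$,
$$
\mathrm E\Big|\sum_{k_1,\dots,k_n}c(k_1,\dots,k_n)\,{:}\hat X_1(k_1)\cdots\hat X_n(k_n){:}\Big|^2\le n!\sum_{k_1,\dots,k_n}|c|^2\prod_i\sigma_1(k_i).\tag{21}
$$
By Gaussian hypercontractivity, every $L^p$ norm of a polynomial of bounded degree is at most a constant times its $L^2$ norm. It is therefore enough to bound second moments at a fixed site.

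For $n\le3$, (21) and (3) bound the second moment of $B_R({:}X_1\cdots X_n{:})(u)$ by $C\sum_{|k|\le R}\sigma_n(k)\le\ell R^n$. This proves the first claim.

For the second claim, consider
$$
W_{RST}=B_R\Big(B_S({:}X_1X_2{:})\cdot B_T\,\mathcal C_K({:}X_3X_4X_5{:})\Big).
$$
We must show that $\|W_{RST}\|_\infty\prec RK^{-1/2}$. If $S\le2R$, the first claim and Proposition 3.1(ii) give $\|W_{RST}\|_\infty\prec ST^{-1/2}\le2RK^{-1/2}$.

Suppose $S\ge4R$. By (20) we may assume $S/2\le T\le2S$, and in particular $T\ge2R>K$. Then $W_{RST}(u)$ is a sum of terms
$$
{:}\hat X_1(k_1)\hat X_2(k_2){:}\ \ {:}\hat X_3(k_3)\hat X_4(k_4)\hat X_5(k_5){:}
$$
with coefficients of modulus at most $CT^{-2}$, supported on
$$
|k_1+k_2|\le S,\qquad|k_1+\dots+k_5|\le R.
$$
Expand the product of the two Wick monomials according to the number of contractions, and apply (21) and (3) to each part.

- With no contraction, the second moment is at most
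$$
CT^{-4}\sum_{|k|\le S}\sigma_2(k)\sum_{l:\,|k+l|\le R}\sigma_3(l)\le\ell\,T^{-4}S^2R^3\le\ell R.
$$
- With one contraction, say $k_2=-k_3$, the new coefficient is at most $CT^{-2}\sum_{k_2:\,|k_1+k_2|\le S}\sigma_1(k_2)\le C/T$. It is supported on $|k_1+k_4+k_5|\le R$. The second moment is at most $\ell\,T^{-2}R^3\le\ell R$.
- With two contractions, the new coefficient is at most $CT^{-2}\sum_{|k|\le S}\sigma_2(k)\le C$. The remaining frequency has modulus at most $R$, so the second moment is at most $CR$.

Thus $\|W_{RST}\|_\infty\prec R^{1/2}\le RK^{-1/2}$. Summing over $S$ and $T$ completes the argument. ∎

### A.3. Proof of Proposition 3.5

Given $\psi$, let $(x_t)_{t\in\mathbb R}$ be the stationary solution of the finite-dimensional Langevin equation for $\Pi_\psi$,
$$
dx_t=-\{x_t+\mathcal Cf(\psi+x_t)\}\,dt+\sqrt2\,dW_t ,
$$
where $W$ is a two-sided Brownian motion on $\mathcal H$ with covariance $\mathcal C$. The conditional law of $W$ does not depend on $\psi$. So $X_t=\sqrt2\int_{-\infty}^te^{\tau-t}dW_\tau$ satisfies (i).

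Put $Y_t=x_t-X_t$. Variation of constants gives (12) on letting the initial time tend to $-\infty$. The integral converges in $L^1$ by stationarity. This proves (ii).

For (iii), put $Z_t=\psi+Y_t=\phi_t-X_t$. We show by descending induction that $Z_t$ has size $K$ at base $K$, uniformly in $t$, along a sequence of scales from $N$ to $M$. For any base scale $K$,
$$
Z_t=Z_t^{(K)}-\int_{-\infty}^te^{\tau-t}\,\mathcal C_Kf(X_\tau+Z_\tau)\,d\tau,\tag{22}
$$
where $Z_t^{(K)}=P_K\phi_t-P_KX_t$ if $K>M$, and $Z_t^{(M)}=\psi$. By (4) and Proposition 3.2, $\|Z_t^{(K)}\|_\infty\prec K^{1/2}$. Proposition 3.3(i) shows that $Z_t^{(K)}$ has size $K$ at base $K$. Since $\mathcal C_N=0$, this starts the induction at $K=N$.

Suppose the claim holds at $K'$. Let $K=K'/q\ge M$, where $q$ is a power of two with $q\le M^{1/5}$. Proposition 3.1(iii) gives
$$
[Z_t]_{1/2,K}\prec qK,\qquad[\,{:}XX'{:}\,Z_t\,]_{-1,K}\prec q\,(qK)^{1/2}.
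$$
So $Z_t$ has size $q^{3/2}K$ at base $K$. By Proposition 3.3(iv), the integral in (22) has size $q^{9/2}\le M\le K$. Hence the claim holds at $K$.

Choose $q$ as large as permitted at each step. Since $M\ge N^\eta$, we reach $K=M$ in at most $1+6/\eta$ steps. This number does not depend on $N$, so the constants in $\prec$ remain uniform. Thus every $\phi_\tau$ is regular, and (12) together with Proposition 3.4 shows that $Y_t$ has size $1$. ∎

### A.4. Proof of Proposition 4.1

We use the processes of Proposition 3.5. Put $\bar\phi_t=\psi+X_t$ and
$$
\bar Y=-\int_{-\infty}^0e^\tau\,\mathcal Cf(\bar\phi_\tau)\,d\tau .
$$
Since $f(\phi_\tau)-f(\bar\phi_\tau)=\int_0^1f'(\bar\phi_\tau+aY_\tau)Y_\tau\,da$, Proposition 3.4 gives $[f(\phi_\tau)-f(\bar\phi_\tau)]_{-1}\prec M^{-1/2}$. By (12) and Proposition 3.3(i), $Y_0-\bar Y$ has size $M^{-1}$.

Now write $f(\phi_0)=f(\bar\phi_0)+f'(\bar\phi_0)\bar Y+g$, where
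$$
g=f'(\bar\phi_0)(Y_0-\bar Y)+3\lambda(X_0+\psi)Y_0^2+\lambda Y_0^3 .
$$
The first term satisfies $[\,\cdot\,]_{-1}\prec M^{-3/2}$ by Proposition 3.4. So do the others, by Proposition 3.3(iii), because $MY_0$ has size $M$. Hence
$$
\|P_Mg\|\le M[g]_{-1}\prec M^{-1/2},
$$
and the same bound holds for $P_M\mathrm E[g\mid\psi]$.

It remains to compute two Gaussian expectations. We have
$$
f(\bar\phi_t)=\sum_{n=0}^3\frac{p^{(n)}(\psi)}{n!}\,{:}X_t^n{:},\qquad f'(\bar\phi_t)=\sum_{n=0}^2\frac{p^{(n+1)}(\psi)}{n!}\,{:}X_t^n{:} .
$$
Wick powers of different orders are orthogonal, and for $\tau\le0$,
$$
\mathrm E\big[{:}X_0^n{:}(u)\ {:}X_\tau^n{:}(u')\big]=n!\,e^{n\tau}\,\Gamma(u-u')^n .
$$
As $(X_t)$ is independent of $\psi$, we obtain $\mathrm E[f(\bar\phi_0)\mid\psi]=p(\psi)$ and
$$
\mathrm E\big[f'(\bar\phi_0)\bar Y\mid\psi\big]=-\sum_{n=0}^2\frac{1}{(n+1)!}\,p^{(n+1)}(\psi)\,\big(\Gamma^{n+1}*p^{(n)}(\psi)\big).
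$$
Comparing (18) with (19) gives $\nabla\log\pi^s-\beta_s=-P_M\mathrm E[g\mid\psi]$. ∎

### A.5. Proof of Proposition 4.2

We compare the Euler scheme with the exact diffusion through relative entropy on path space, as in [9]. Let $(\psi_t)$ be the stationary solution of
$$
d\psi_t=\nabla\log\pi^s(\psi_t)\,dt+\sqrt2\,dW_t ,
$$
where $W$ is now a standard Brownian motion on $\operatorname{Ran}P_M$. Let $\mathsf P_t$ be its semigroup.

By (4) and (6), $\|p^{(n)}(\psi)\|_\infty\prec M^{(3-n)/2}$ for every convex combination $\psi$ of $0$, $\psi_t$ and $\psi_\tau$. Convolution with $\Gamma$ or $\Gamma^2$ has norm at most $C$ on $L^2$ and on $L^\infty$, since $\int\Gamma^2\le\sum_k\sigma_1(k)^2\le C$. Convolution with $\Gamma^3$ has norm at most $\ell$ on $L^2$ by (3), and the term of (19) that contains it is linear in $\psi$.

Differentiating (19) therefore shows that the Jacobian of $\beta_s$ at these points has norm $\prec M^2$ on $L^2$. Since $\beta_s(0)=0$, we get $\|\beta_s(\psi_t)\|\prec M^{5/2}$. By Proposition 4.1, the same bound holds for $\nabla\log\pi^s(\psi_t)$.

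Let $\tau=h\lfloor t/h\rfloor$. The dimension of $\operatorname{Ran}P_M$ is $(2M+1)^3$, so
$$
\|\psi_t-\psi_\tau\|\prec hM^{5/2}+h^{1/2}M^{3/2}\le2M^{-5/2}.
$$
With the Jacobian bound and Proposition 4.1, this shows that
$$
d_t:=\nabla\log\pi^s(\psi_t)-\beta_s(\psi_\tau)\qquad\text{satisfies}\qquad\|d_t\|\prec M^{-1/2}.
$$

The sequence $(\psi_{nh})$ solves the Euler recursion exactly if the driving Brownian motion is replaced by $\widehat W_t=W_t+2^{-1/2}\int_0^td_{t'}\,dt'$. The law of a Brownian motion plus an adapted drift has relative entropy, with respect to Wiener measure, at most half the expected time integral of the squared drift [21, Proposition 1]. We apply this conditionally on $\psi_0$ and then pass to the endpoint of the recursion:
$$
\int\mathrm{KL}\big(\mathsf P_{t_*}(\psi,\cdot)\,\|\,\mathsf T_s(\psi,\cdot)\big)\,\pi^s(d\psi)\le\frac14\int_0^{t_*}\mathrm E\|d_t\|^2dt\le C_\epsilon N^\epsilon M^{-1}.
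$$
The Poincaré inequality for $\pi^s$ gives
$$
\int\big|\mathsf P_{t_*}(\psi,A)-\pi^s(A)\big|\,\pi^s(d\psi)\le e^{-t_*/C}\le C/N .
$$
Pinsker's inequality and the triangle inequality finish the proof. ∎

## References

[1] M. S. Albergo, G. Kanwar and P. E. Shanahan. Flow-based generative models for Markov chain Monte Carlo in lattice field theory. *Phys. Rev. D* 100 (2019), 034515.

[2] N. Barashkov and M. Gubinelli. The $\Phi^4_3$ measure via Girsanov's theorem. *Electron. J. Probab.* 26 (2021). arXiv:2004.01513.

[3] G. G. Batrouni, G. R. Katz, A. S. Kronfeld, G. P. Lepage, B. Svetitsky and K. G. Wilson. Langevin simulations of lattice field theories. *Phys. Rev. D* 32 (1985), 2736–2747.

[4] R. Bauerschmidt and B. Dagallier. Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures. *Comm. Pure Appl. Math.* 77 (2024). arXiv:2202.02295.

[5] A. Beskos, K. Kalogeropoulos and E. Pazos. Advanced MCMC methods for sampling on diffusion pathspace. *Stochastic Process. Appl.* 123 (2013), 1415–1453.

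[6] A. Beskos, F. J. Pinski, J. M. Sanz-Serna and A. M. Stuart. Hybrid Monte Carlo on Hilbert spaces. *Stochastic Process. Appl.* 121 (2011), 2201–2230.

[7] F. Casas, J. M. Sanz-Serna and L. Shaw. Split Hamiltonian Monte Carlo revisited. *Stat. Comput.* 32 (2022). arXiv:2207.07516.

[8] R. Catellier and K. Chouk. Paracontrolled distributions and the 3-dimensional stochastic quantization equation. *Ann. Probab.* 46 (2018), 2621–2679.

[9] A. S. Dalalyan. Theoretical guarantees for approximate sampling from smooth and log-concave densities. *J. R. Stat. Soc. Ser. B* 79 (2017), 651–676.

[10] G. Da Prato and A. Debussche. Strong solutions to the stochastic quantization equations. *Ann. Probab.* 31 (2003), 1900–1916.

[11] L. Del Debbio, J. Marsh Rossney and M. Wilson. Efficient modelling of trivializing maps for lattice $\phi^4$ theory using normalizing flows: a first look at scalability. arXiv:2105.12481 (2021).

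[12] W. Detmold and M. G. Endres. Scaling properties of multiscale equilibration. arXiv:1801.06132 (2018).

[13] S. Duane, A. D. Kennedy, B. J. Pendleton and D. Roweth. Hybrid Monte Carlo. *Phys. Lett. B* 195 (1987), 216–222.

[14] J. Fröhlich, B. Simon and T. Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. *Comm. Math. Phys.* 50 (1976), 79–95.

[15] J. Goodman and A. D. Sokal. Multigrid Monte Carlo method. Conceptual foundations. *Phys. Rev. D* 40 (1989), 2035–2071.

[16] L. Gross. Logarithmic Sobolev inequalities. *Amer. J. Math.* 97 (1975), 1061–1083.

[17] M. Hairer, S. Kusuoka and H. Nagoji. Singularity of solutions to singular SPDEs. arXiv:2409.10037 (2024).

[18] M. Hairer, A. M. Stuart and S. J. Vollmer. Spectral gaps for a Metropolis–Hastings algorithm in infinite dimensions. *Ann. Appl. Probab.* 24 (2014), 2455–2490.

[19] A. Hasenfratz, E. T. Neil, L. Parato and N. Schwartz. Renormalization-guided cascade upscaling for lattice field generation. arXiv:2608.28581 (2026).

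[20] J. Laskar and P. Robutel. High order symplectic integrators for perturbed Hamiltonian systems. *Celestial Mech. Dynam. Astronom.* 80 (2001), 39–62.

[21] J. Lehec. Representation formula for the entropy and functional inequalities. *Ann. Inst. Henri Poincaré Probab. Stat.* 49 (2013), 885–899.

[22] M. Lüscher. Trivializing maps, the Wilson flow and the HMC algorithm. *Comm. Math. Phys.* 293 (2010), 899–919.

[23] T. Marchand, M. Ozawa, G. Biroli and S. Mallat. Wavelet conditional renormalization group. arXiv:2207.04941 (2022).

[24] R. I. McLachlan. Composition methods in the presence of small parameters. *BIT* 35 (1995), 258–268.
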